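\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cof}{\operatorname{cof}}

\begin{document}
\title{Finite Time Blowup of the 2D Incompressible Elastodynamics with a Smooth Force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
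We construct smooth solutions of incompressible Hookean elastodynamics on the two dimensional torus which blow up in finite time. The body force is $C^\infty$ in space and time through the blowup time $T$, and is arbitrarily small in any prescribed $C^M$ norm. The velocity and the strain remain uniformly small and the energy is almost constant, but all of the energy reaches infinite frequency at time $T$. Every Sobolev norm of order $s>0$ above the energy grows at least like $(T-t)^{-s}$. Thus the null structure which keeps the highest-order energy bounded for small localized data does not exclude singularities. The proof combines a transverse instability of standing shear waves, the homoclinic orbits it creates, and a control argument which doubles the frequency of the wave.
\end{abstract}

\quad{2020 Mathematics Subject Classification: 35B44, 35L72, 35Q74, 74B20.}

\section{Introduction}
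A basic question about a conservative system is whether it can move its energy to arbitrarily small scales, and how fast. For the two dimensional Euler equations this can happen at a double exponential rate \cite{KS}, but never in finite time. For the cubic Schr\"odinger equation on the torus, Sobolev norms can grow by any prescribed factor \cite{CKSTT}. We study this question for incompressible elastodynamics.

The flow map $X(t,y)$ of an incompressible Hookean material under a body force $f$ is a critical point of
\[
\iint \Big(\frac12|\partial_tX|^2-\frac12|\nabla X|^2+p\,(\det\nabla X-1)+f\cdot X\Big)\,dy\,dt ,
\]
where $p$ is the pressure. It solves
\begin{equation}\label{El}
(\partial_t^2-\Delta)X+(\nabla X)^{-\top}\nabla p=f,\qquad \det\nabla X=1 .
\end{equation}
This system is linearly degenerate in a strong sense. Its characteristics are the fixed light cones, and plane shear waves of any size solve the linear wave equation. For $f=0$ and small localized data on $\R^2$, Lei \cite{Lei} proved global existence, and Cai \cite{Cai} proved that the highest-order energy is bounded for all time, so that no cascade takes place.

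It is natural to ask whether the structure of \eqref{El} prevents singularities altogether. We show that it does not. On the torus, with a smooth and arbitrarily small force, the entire energy can cascade to infinite frequency in finite time.

\subsection{A review of related results}
For small data, global existence in three dimensions is due to Sideris and Thomases \cite{ST}. In two dimensions, Lei, Sideris and Zhou \cite{LSZ} obtained almost global solutions, before the global results of Lei \cite{Lei}, Wang \cite{Wang} and Cai \cite{Cai}. Zhang and Zhou \cite{ZZ} reduced the hypothesis to smallness in the critical Besov space. The local theory at low regularity is developed in \cite{AK,Zhang}. The classical singularities of elastic waves \cite{John} come from genuine nonlinearity, which \eqref{El} lacks. We know of no earlier example of blowup for \eqref{El} from smooth data of finite energy, in two or three dimensions, with a smooth force or with none.

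For fluids, C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM1,CM2} introduced a construction of forced singularities by infinitely many layers; see also \cite{ABC}. Blowup with a smooth force for the three dimensional Navier--Stokes equations was announced by OpenAI, see \cite{LR}. For the unforced Euler equations see \cite{Zheng}. We take from these works the principle that an instability can amplify seeds which are small enough to be supplied by a smooth force. Their amplification uses the stretching of short waves carried by the flow. In \eqref{El} the elastic restoring force acts in every direction and dominates at short wavelengths, so a different mechanism is needed.

Our mechanism is closer to Arnold diffusion \cite{Arnold}. The use of many homoclinic excursions to steer a system along an invariant manifold comes from the theory of scattering maps \cite{DLS,GLS}. The selection of one transition by its spectral gap is borrowed from quantum control, see for example \cite{CMSB}. A configuration which reproduces itself at a smaller scale also underlies Tao's blowup for an averaged Navier--Stokes equation \cite{Tao}. No theorem from these papers is used below.

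\subsection{Notations and main theorem}
Let $\T=\R/2\pi\Z$, $X=y+Y$, $\Box=\partial_t^2-\Delta$ and $\partial=(\partial_t,\nabla)$. Put
\[
\cF(Y,p)=\Box Y+\cof(I+\nabla Y)\nabla p,\qquad \cD(Y)=\nabla\cdot Y+\det\nabla Y .
\]
Then \eqref{El} reads
\begin{equation}\label{El2}
\cF(Y,p)=f,\qquad \cD(Y)=0 .
\end{equation}

\begin{thm}\label{main}
Let $M\in\mathbb N$ and $\epsilon>0$. There exist $a>0$, $T\in(0,\epsilon)$, a force $f\in C^\infty([0,\infty)\times\T^2)$ with
\[
\|f\|_{C^M([0,\infty)\times\T^2)}\le\epsilon,\qquad f=0\ \text{ for } t\ge T,
\]
and a smooth solution $(Y,p)$ of \eqref{El2} on $[0,T)\times\T^2$, with $Y(0)=0$ and $\partial_tY(0)$ a trigonometric polynomial, such that the following holds.
\begin{itemize}
\item[(i)] For all $t<T$,
\[
\|\partial Y(t)\|_{L^\infty}\le\epsilon,\qquad
\Big|\frac1{4\pi^2}\int_{\T^2}|\partial Y(t)|^2dy-a\Big|\le\epsilon a .
\]
\item[(ii)] For every $s>0$ there are $c_s,C_s>0$ such that for all $t<T$,
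\[
c_s(T-t)^{-s}\le\|\partial Y(t)\|_{H^s}\le C_s(T-t)^{-(1+\epsilon)s}.
\]
\item[(iii)] As $t\to T$, $(Y,p)\to0$ uniformly and $\partial Y\to0$ weakly in $L^2$.
\end{itemize}
\end{thm}

\begin{remark}
Smooth solutions are unique, by the $L^2$ energy estimate for the Eulerian velocity, the deformation tensor and $X^{-1}$. Hence no smooth solution with these data and this force extends to time $T$. The Eulerian force $f\circ X^{-1}$ is also smooth, since $f$ is flat at $T$ and the derivatives of $X$ grow polynomially. Adding a trivial variable gives the same theorem on $\T^3$.
\end{remark}

\begin{remark}
One can also start from rest. The solution begins as a linear shear wave, which an arbitrarily small smooth force builds up if it is given enough time. By (iii), setting $Y=0$ for $t\ge T$ gives a Lipschitz weak solution which loses all its energy at the instant $T$.
\end{remark}

\begin{remark}
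The proof uses both the force and the periodicity. We do not settle the case $f=0$, or the problem on $\R^2$. The data are small in the norm of (i), but large in the critical norm.
\end{remark}

\subsection{Key ideas}
The standing shear waves $Y=(0,h(t+y_1)-h(t-y_1))$ are exact solutions, and their harmonics exchange no energy. We show that a wave containing the harmonics $m$ and $2m$ is unstable to perturbations with a small transverse wave number $\kappa$. Near the edge of the unstable band the instability saturates. This gives an approximate homoclinic orbit, accurate to any order, which leaves the family of shear waves and returns with a slightly different profile $h$.

The change of $h$ depends on $\kappa$, which we may choose anew at each excursion. The resulting control system can move all the energy from the harmonics $1,2$ to the harmonics $2,4$. It can also make the odd harmonics smaller than any power of $\kappa$. The wave then has half its former period, and we repeat.

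Two points make the iteration close. First, the small parameter is the angle $\kappa$ and not the amplitude, so it can tend to zero although no energy is lost. Second, one doubling takes $\kappa^{-C}$ periods, where $C$ does not depend on the accuracy. At frequency $k$ we take $\kappa\sim k^{-c}$. The times $k^{-1+Cc}$ are then summable, while the errors, which form the force, decay faster than any power of $k$.

Section \ref{pre} sets up the notation. Section \ref{res} computes the resonant interactions and locates the instability. Section \ref{hom} constructs the homoclinic excursion. The control argument and the proof of Theorem \ref{main} are in the last section.

\section{Preliminaries}\label{pre}

\subsection{Shear waves and weighted norms}
A \emph{profile} is a real trigonometric polynomial $h(v)=\sum_{n\ne0}h_ne^{inv}$. Put
\[
w_h(t,x)=h(t+x)-h(t-x),\qquad e_n=8n^2|h_n|^2,\qquad E(h)=\sum_{n>0}e_n .
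\]
Then $Y=(0,w_h(t,y_1))$, $p=0$ solves \eqref{El2} with $f=0$, and the spatial mean of $|\partial Y|^2$ is $E(h)$.

The parameters are chosen in this order: a large absolute integer $n_0$; an energy $a\le10^{-4}n_0^{-2}$; an accuracy $N$; a degree $J=J(N)\ge100$; and $\mu>0$, small in terms of $a$ and $N$. Let $\rho=\mu^{-1/n_0}$ and $\omega\in(0,1]$. For $F=\sum F_{nlj}e^{i(nt+lx+j\varphi)}$ on $\T^3$, and for profiles, define
\[
\|F\|=\sum\rho^{\max(|n|,|l|,|j|)}\omega^{-\iota(l)}|F_{nlj}|,\qquad
\|h\|=\sum\rho^{|n|}\omega^{-\iota(n)}|h_n| ,
\]
where $\iota(l)$ is $1$ for odd $l$ and $0$ for even $l$. The \emph{degree} of $F$ is the largest $\max(|n|,|l|,|j|)$ that occurs. The weight is even and submultiplicative, so $\|FG\|\le\|F\|\|G\|$. The factor $\omega$ will record that errors in the odd harmonics are proportional to the odd harmonics.

The letter $C$ denotes absolute constants. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $a,N,J$, but not on $\mu,\omega,h$. For functions and operators, $O(\cdot)$ refers to the unweighted norm. We write $F=O_*(B)$ if $\|F\|\lesssim\rho^CB$ in the weighted norm. Only finitely many such exponents $C$ occur, and they do not depend on $n_0$. We fix $n_0$ so large that $\rho^C\le\mu^{-1/2000}$ for all of them. \emph{Polynomially bounded} means bounded by $\mu^{-C}$ in the weighted norm.

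Let $m\in\{1,2\}$, with $\omega=1$ if $m=1$. A profile of degree at most $J$ is \emph{$m$-admissible} if
\begin{equation}\label{adm}
\|h\|\le\rho^5,\quad E(h)\le2a,\quad e_{2m}\ge\frac a{50},\quad e_m-e_{jm}\ge\frac a{50}\quad(j\ge2).
\end{equation}
This depends only on the moduli $|h_n|$. For such $h$ define
\begin{gather*}
\gamma=\sqrt{1-e_m},\qquad \mathcal C(h)=\Re\big(i\bar h_m(h^2)_m\big),\\
\Gamma_\kappa(h)=\gamma-4m^2\kappa\,\mathcal C(h)+|\kappa|e_m|h_{2m}| .
\end{gather*}
A real number $\kappa$, of either sign, is \emph{nonresonant} for $h$ if
\begin{equation}\label{nonres}
\mu\le|\kappa|\le3\mu,\qquad |\Gamma_\kappa(h)-jm/n|\ge\mu^{3/2}\quad(1\le j,n\le J).
\end{equation}

\subsection{The action with three phases}
We look for functions of $t$, $x=y_1$ and $\varphi=\delta y_1+\kappa y_2$, where $\delta=-\kappa^2d$ and $|d|\le1$. Thus $\partial_1=\partial_x+\delta\partial_\varphi$, $\partial_2=\kappa\partial_\varphi$, and
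\[
\det\nabla Y=\kappa[Y^1,Y^2],\qquad [A,B]=A_xB_\varphi-A_\varphi B_x .
\]
We take $Y$ odd and $p$ even in $(x,\varphi)$. Let $\av F$ be the mean in $x$, let $\widetilde F=F-\av F$, and let $(\cdot,\cdot)$ be the normalized $L^2(\T^3)$ product. Note that
\begin{equation}\label{mean}
\av{[A,B]}=\partial_\varphi\av{A_xB}.
\end{equation}

The mode $(l,j)\neq(0,0)$ has wave vector $\xi=(l+j\delta,j\kappa)$. Define Fourier multipliers $\mathbf e$ and $\Lambda=i\,\mathbf e\cdot\xi$ by
\[
\mathbf e=\operatorname{sgn}(l)\frac{\xi}{|\xi|}\quad(l\ne0),\qquad
\mathbf e=\frac{(-\kappa d,1)}{\sqrt{1+\kappa^2d^2}}\quad(l=0).
\]
Then $\nabla=\mathbf e\Lambda$, and on each mode $\mathbf e$ and $\kappa\Lambda^{-1}$ are analytic in $(\kappa,d)$, including at $\kappa=0$. Write
\[
Y=\mathbf e^\perp\psi+\mathbf e\,\Phi,\qquad P=\Lambda p,\qquad \mathbf e^\perp=(-\mathbf e_2,\mathbf e_1).
\]
Let $\mathcal V$ be the finite dimensional space of real $U=(\psi,\Phi,P)$, odd in $(x,\varphi)$, where $\psi$ has degree at most $J$ and $\Phi,P$ have degree at most $4J$. On $\mathcal V$ consider the cubic polynomial
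\[
S(U)=\tfrac12(\Box\psi,\psi)+\tfrac12(\Box\Phi,\Phi)+\big(P,\Phi+\kappa\Lambda^{-1}[Y^1,Y^2]\big).
\]
Since $S=\frac12(\Box Y,Y)-(p,\cD)$, the gradient $\nabla S$ is the projection onto $\mathcal V$ of
\begin{equation}\label{grad}
(\mathbf e^\perp\cdot\cF,\ \mathbf e\cdot\cF,\ \Lambda^{-1}\cD).
\end{equation}

The \emph{resonant space} $\cR\subset\mathcal V$ consists of the $(r,0,0)$ such that $r$ has only modes with $|n|=|l|\ne0$. We identify $(r,0,0)$ with $r$. It contains the space $\cM$ of the shear waves $w_h$, on which $S$ and $\nabla S$ vanish. The modes with $\varphi$-frequency $\pm j$ form \emph{sector} $j$. Sector $0$ of $\cR$ is $\cM$, and the Hessian of $S$ at a point of $\cM$ preserves sectors.

\subsection{Approximate solutions}
For a spatially periodic function on a time interval, let $|F|_b$ be the sum, over space-time derivatives of order at most $b$, of the supremum in time of the $\ell^1$ norm of the spatial Fourier coefficients.

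Fix a positive integer $k$. A \emph{connection} from $h$ to $h'$ is a smooth pair $(Y,p)$ on a compact time interval, $2\pi k$-periodic in $y$, which equals $((0,w_h),0)$ near the initial time and $((0,w_{h'}),0)$ near the final time, and satisfies
\begin{equation}\label{conn}
|\cF(Y,p)|_N\le\mu^N,\qquad |\cD(Y)|_N\le\mu^N .
\end{equation}
Connections will be concatenated, and these bounds are understood on each piece. The next lemma removes the error in the constraint.

\begin{lem}\label{fix}
There is an absolute $c_0>0$ with the following property. If $Y$ is smooth on an interval times $\T^2$ and $|\nabla Y|_0+|\cD(Y)|_0\le c_0$, there is a smooth $\chi$ of mean zero with $\cD(Y+\nabla\chi)=0$. It is determined at each time by $Y$ at that time, and it vanishes when $\cD(Y)$ does. If $B\ge1$, $|\nabla Y|_b\le B$ and $B^b|\cD(Y)|_b\le1$, then $|\Delta\chi|_b\le C_bB^b|\cD(Y)|_b$.
\end{lem}
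\begin{proof}
The equation is
\[
\Delta\chi=-\cD(Y)-\cof\nabla Y:\nabla^2\chi-\det\nabla^2\chi ,
\]
and each term has mean zero. The right side is a contraction for $\Delta\chi$ in a small ball of the algebra of absolutely convergent Fourier series. The implicit function theorem, with time and spatial translations as parameters, gives smoothness. Differentiating gives
\[
|\Delta\chi|_b\le C_b\big(|\cD(Y)|_b+B|\Delta\chi|_{b-1}+|\Delta\chi|_{b-1}^2\big),
\]
and the estimate follows by induction.
\end{proof}

\section{The transverse instability of shear waves}\label{res}

\subsection{The resonant part of the action}
Every $r\in\cR$ can be written as
\[
r=G(t+x,\varphi)+F(t-x,\varphi),\qquad F(v,\varphi)=-G(v,-\varphi).
\]
We write $g_n(\varphi)=\sum_jg_{n,j}e^{ij\varphi}$ and $f_n(\varphi)$ for the Fourier coefficients of $G$ and $F$ in $v$.

\begin{lem}\label{LS}
Let $|\kappa|\le3\mu$. For $r\in\cR$ with $\|r\|\le\rho^6$ there is $U(r)\in r+\cR^\perp$, analytic in $(r,\kappa,d)$, such that
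\[
\nabla S(U(r))\in\cR,\qquad U(r)=r+O_*(|\kappa|),\qquad U(w_h)=w_h .
\]
For $\kappa\neq0$, the $\cR^\perp$ block of the Hessian of $S$ at $U(r)$ has an inverse of size $O_*(\kappa^{-2})$. The function $\Sigma(r)=S(U(r))$ satisfies
\begin{equation}\label{Sigma}
\frac{\Sigma}{2\kappa^2}=\sum_{n>0}\Big\{\sum_j(j^2-2njd)|g_{n,j}|^2-\frac{n^2}{\pi}\int_\T|\Omega_n|^2d\varphi\Big\}+O_*(\kappa^2),
\end{equation}
where
\[
\Omega_n=\partial_\varphi(g_nf_n)-\frac\kappa2\partial_\varphi^2\big((G^2)_nf_n+g_n(F^2)_n\big).
\]
The remainder estimates also hold for the gradient and for further derivatives in $r$ and $d$. For $r$ in a bounded set of the unweighted norm, they hold with $O$ in place of $O_*$.
\end{lem}
\begin{proof}
All maps below are convergent series built from products and Fourier multipliers. We work on slightly larger complex balls, so their derivatives obey the same bounds. So do the transposes of their derivatives, because the weight is even.

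\emph{The constraint.} Let $\Pi$ be the truncation to degree $4J$. By \eqref{mean}, the equation $\partial_PS=0$ is
\begin{equation}\label{con}
\widetilde\Phi=-\kappa\Lambda^{-1}\Pi\widetilde{[Y^1,Y^2]},\qquad
\av\Phi=-(1+\kappa^2d^2)^{-1/2}\,\Pi\av{\widetilde Y^1_x\widetilde Y^2}.
\end{equation}
The second equation gives $\av\Phi$ in terms of $\widetilde\psi$ and $\widetilde\Phi$. After substitution, the first is a contraction for $\widetilde\Phi$ with constant $O_*(|\kappa|)$. The solution satisfies $\Phi=O_*(|\kappa|)$, and
\begin{align*}
\widetilde Y^1&=\widetilde\Phi-\kappa\partial_x^{-1}\widetilde\psi_\varphi+O_*(|\kappa|^3),&
\widetilde Y^2&=\widetilde\psi+O_*(\kappa^2),\\
\av{Y^1}&=-\av\psi+O_*(\kappa^2),&
\av{Y^2}&=O_*(|\kappa|).
\end{align*}
Insert this in \eqref{con}. The truncation does not affect products of at most three factors $\psi$, and $\av{\widetilde\psi_x\widetilde\psi}=0$. Hence
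\begin{equation}\label{Phi1}
\widetilde\Phi=-\kappa\av\psi_\varphi\widetilde\psi+O_*(\kappa^2),\qquad
\av\Phi=\frac\kappa2\partial_\varphi\av{\widetilde\psi^2}+O_*(\kappa^2).
\end{equation}
The same substitution shows that the derivative of the constraint in $\Phi$ has an inverse of size $O_*(1)$. So $\partial_\Phi S=0$ determines $P=O_*(|\kappa|)$, and the $(\Phi,P)$ block of the Hessian has an inverse of size $O_*(1)$. We are left with the function $\frac12(\Box\psi,\psi)+\frac12(\Box\Phi,\Phi)$ of $\psi$, whose gradient is $\Box\psi+D\Phi^\top\Box\Phi$.

\emph{The nonresonant modes.} Write $\psi=r+\psi_1+\psi_0$, where $\psi_1$ contains the modes $|n|\ne|l|$ and $\psi_0$ the modes $n=l=0$. On the former $\Box$ has a bounded inverse. A contraction gives $\psi_1=O_*(\kappa^2)$ as a function of $(r,\psi_0)$.

On the latter, $\Box$ has symbol $\kappa^2j^2(1+\kappa^2d^2)$. By \eqref{Phi1}, $D_{\psi_0}\av\Phi=O_*(\kappa^2)$. Also $\Box\widetilde\Phi=O_*(\kappa^2)$, because $r\,\partial_\varphi\psi_0$ has only modes $|n|=|l|$. Thus the $\psi_0$ component of $D\Phi^\top\Box\Phi$ is $O_*(|\kappa|^3)$. Dividing by $\kappa^2$, we obtain a contraction which is analytic at $\kappa=0$, and $\psi_0=O_*(|\kappa|)$. These successive eliminations also give the bound on the inverse.

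\emph{The expansion.} Now $\av\psi=O_*(|\kappa|)$, so $\widetilde\Phi=O_*(\kappa^2)$. With $\sigma=\partial_x^{-1}r_\varphi$,
\[
\widetilde\Phi_x=-\kappa\av\psi_\varphi r_x+\kappa^2\widetilde{[\sigma,r]}+O_*(|\kappa|^3).
\]
By \eqref{mean}, $\av{r[\sigma,r]}=\frac12\av{[\sigma,r^2]}=\frac16\partial_\varphi^2\av{r^3}$. Therefore \eqref{con} gives
\[
\av\Phi=\frac\kappa2\partial_\varphi\av{r^2}-\frac{\kappa^2}6\partial_\varphi^2\av{r^3}+O_*(|\kappa|^3).
\]
The time dependent part of the two main terms is $\kappa\sum_{n\ne0}\Omega_ne^{2int}$. The contributions of $\psi_0,\psi_1,\widetilde\Phi$ to $\Sigma$ are $O_*(\kappa^4)$, so
\[
\Sigma=\tfrac12(\Box r,r)-\tfrac12\big(\partial_t\av\Phi,\partial_t\av\Phi\big)+O_*(\kappa^4).
\]
The symbol of $\Box$ on $e^{in(t+x)+ij\varphi}$ is $\kappa^2(j^2-2njd)+O(\kappa^4)$, and $(r,r)=4\sum_{n>0,j}|g_{n,j}|^2$. This yields \eqref{Sigma}.
\end{proof}

\subsection{The edge of the unstable band}
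Fix an $m$-admissible $h$ and a nonresonant $\kappa$. Write
\[
\nabla S(w_h+V)=LV+\tfrac12\mathcal T(V,V).
\]
The form $(\mathcal T(\cdot,\cdot),\cdot)$ is symmetric, and it vanishes if two of its arguments lie in $\cM$. By Lemma \ref{LS}, $D^2\Sigma(w_h)$ is the Schur complement of $L$ on $\cR$. Define
\[
\mathcal I(\psi,\Phi,P)=(\psi,\Phi,0),\qquad \cJ=2\partial_t\mathcal I .
\]
The operator $\cJ$ is antisymmetric, and invertible on $\cM$.

Let $\alpha=(1+\gamma)/2$ and $\beta=(1-\gamma)/2$. For $b\in\mathbb C$, let $r_b\in\cR$ be given by $g_m=b(\alpha e^{i\varphi}+\beta e^{-i\varphi})$ and $g_n=0$ for the other $n>0$.

\begin{lem}\label{edge}
There is $d_0$ with $2md_0=\Gamma_\kappa(h)+O(\mu^2)$ such that, at $d=d_0$,
\[
\ker L=\cM\oplus\R Z .
\]
Here $Z$ lies in sector $1$, and
\begin{equation}\label{Z}
Z=r_b+O_*(\mu),\qquad |b|=1,\qquad \kappa\, i\bar b^2h_{2m}=-|\kappa||h_{2m}| .
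\end{equation}
The inverse $R$ of $L$ on $(\ker L)^\perp$, extended by zero, is polynomially bounded. The pair $(d_0,Z)$ extends analytically to nearby profiles with $LZ=0$, and $Z-r_b$ and its derivative in $h$ are $O(\mu)$.
\end{lem}
\begin{proof}
In sector $j\ge1$ put $g_n=h_n+\alpha_ne^{ij\varphi}+\beta_ne^{-ij\varphi}$. The linear part of $g_nf_n$ is $-2h_n(\alpha_n+\beta_n)\cos j\varphi$. So the quadratic part of \eqref{Sigma} is $Q_0+\kappa Q_1+O_*(\mu^2)$, where $Q_1=O_*(1)$ and
\begin{equation}\label{Q0}
Q_0=\sum_{n>0}\Big\{(j^2-2njd)|\alpha_n|^2+(j^2+2njd)|\beta_n|^2-\frac{j^2e_n}2|\alpha_n+\beta_n|^2\Big\}.
\end{equation}
Suppose that $2md=\gamma+O(\mu)$. The determinant of the $n$-th block is
\[
j^2\big(j^2(1-e_n)-(n/m)^2(1-e_m)\big)+O(\mu).
\]

If $n\le10n_0$ and $n\ne jm$, this has modulus $\gtrsim1$ by the smallness of $a$. If $n=jm$ with $j\ge2$, it has modulus $\gtrsim1$ by \eqref{adm}. If $n>10n_0$, then $|h_n|\le\mu^9$. Up to $O(\mu^9)$ the block is then diagonal, with entries $\frac{nj}m(\frac{jm}n\mp2md)$. In each sector at most one such $n$ has $|jm/n-2md|<\frac13J^{-2}$. We call it exceptional. Sectors $1$ and $2$ have no exceptional $n$.

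\emph{Sector $1$.} At $2md=\gamma$, the kernel of $Q_0$ is the real plane $\{r_b:b\in\mathbb C\}$, and $Q_0$ has a bounded inverse on the complement. We compute $Q_1$ on this plane. The perturbations of $G$ and $F$ are
\[
Ae^{i\varphi}+\bar Ae^{-i\varphi}\quad\text{and}\quad-\bar Ae^{i\varphi}-Ae^{-i\varphi},
\qquad A=\alpha be^{imv}+\beta\bar be^{-imv}.
\]
For $n\ne m$ the linear part of $\Omega_n$ has a factor $\kappa$, so it does not contribute. We have $(hA)_m=\beta\bar bh_{2m}$ and $(h\bar A)_m=\alpha\bar bh_{2m}$. Thus the coefficient of $e^{i\varphi}$ in the linear part of the odd function $\Omega_m$ is
\[
-ih_mb+\frac{\kappa\gamma}2\big(b(h^2)_m+2\bar bh_mh_{2m}\big).
\]
It follows that
\begin{equation}\label{Q1}
Q_1(r_b)=-4m^2\gamma\big(|b|^2\mathcal C(h)+2|h_m|^2\Re(i\bar b^2h_{2m})\big).
\end{equation}
Put $2md=\gamma+\kappa\vartheta$. Since $\alpha^2-\beta^2=\gamma$, the Schur complement on the plane is
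\begin{equation}\label{schur}
-\kappa\gamma\big\{(\vartheta+4m^2\mathcal C(h))|b|^2+e_m\Re(i\bar b^2h_{2m})+O(\mu)|b|^2\big\}.
\end{equation}
The form in braces is analytic in $(h,\kappa,\vartheta)$. At $\kappa=0$ it has the distinct eigenvalues $\vartheta+4m^2\mathcal C(h)\pm e_m|h_{2m}|$. By the implicit function theorem it is degenerate at a value
\[
\vartheta=-4m^2\mathcal C(h)+\operatorname{sgn}(\kappa)e_m|h_{2m}|+O(\mu).
\]
This defines $d_0$. The null direction is $b+O(\mu)$, with $b$ as in \eqref{Z}. We record that the other eigenvalue of \eqref{schur} is negative and of size $\sim\mu$, with eigenvector $ib+O(\mu)$. Lifting the null vector gives $Z$, together with its analytic dependence on $h$.

\emph{Sectors $j\ge2$.} A Neumann series inverts the form off the exceptional variable $\alpha_n$. By \eqref{nonres}, the entry of $Q_0$ for this variable has modulus $\gtrsim\mu^{3/2}$. The restriction of $Q_1$ to frequency $n$ contains a factor $h_n=O(\mu^9)$. Hence the Schur complement differs from that entry by $O_*(\mu^2)$, and it is invertible.

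The weight is constant on each block of \eqref{Q0}, so all these inversions are polynomially bounded. Lemma \ref{LS} transfers the conclusions to $L$.
\end{proof}

From now on $L$ and $\mathcal T$ are taken at $d=d_0$. Let $\Pi_\cM$ be the orthogonal projection onto $\cM$. Define $W\in\cM$ and three further vectors by
\begin{gather*}
\cJ W=-\tfrac12\Pi_\cM\mathcal T(Z,Z),\\
A_1=\mathcal T(W,Z),\qquad A_2=\cJ Z,\qquad A_3=\tfrac12\mathcal T(Z,Z)+\cJ W .
\end{gather*}
The vectors $A_1,A_2$ lie in sector $1$, and $A_3$ in sectors $0$ and $2$. All three are orthogonal to $\ker L$; for $A_1$ this follows from $(A_1,Z)=-2(\cJ W,W)=0$. With $R_{ij}=(RA_i,A_j)$ and $L'=\partial_dL$, put
\[
\mathfrak l=(L'Z,Z),\qquad \mathfrak m=R_{22}+(\mathcal IZ,Z),\qquad
\mathfrak c=2R_{12}-2R_{33}-2(W,W).
\]
Finally, define a vector field on profiles by
\begin{equation}\label{X}
\cX_\kappa(h)_n=-\frac{im}n\frac{\partial H}{\partial\bar h_n},\qquad
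H=|h_m|^2+\gamma\kappa\,\mathcal C(h)-2\gamma|\kappa||h_m|^2|h_{2m}| ,
\end{equation}
for $1\le n\le J$. Here $\gamma$ is held constant in the differentiation.

\begin{lem}\label{coef}
The profile of $W$ is $2m\kappa^2(1+O(\mu))\big(\cX_\kappa(h)+O_*(\mu^2)\big)$, with a real scalar factor. The numbers $\mathfrak l,\mathfrak m,\mathfrak c$ are negative, and
\[
|\mathfrak l|\sim\mu^2,\qquad|\mathfrak m|\sim\mu^{-3},\qquad|\mathfrak c|\sim\mu^2 .
\]
\end{lem}
\begin{proof}
Let $Z_\cR$ be the resonant part of $Z$. Keeping it fixed, consider $\lambda(h')=\frac12D^2\Sigma(w_{h'})[Z_\cR,Z_\cR]$. A Schur complement is a critical value in the eliminated variables, so $\nabla\lambda(h)=\frac12\Pi_\cM\mathcal T(Z,Z)$. By \eqref{Z}, \eqref{Q0} and \eqref{Q1}, up to a constant $\lambda(h')$ equals
\[
-8m^2\kappa^2\big\{(1+O(\mu))|h'_m|^2+\gamma\kappa\,\mathcal C(h')+2\gamma\kappa|h'_m|^2\Re(i\bar b^2h'_{2m})+O_*(\mu^2)\big\},
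\]
where the factor $1+O(\mu)$ does not depend on $h'$. At $h'=h$, the functions $\kappa\Re(i\bar b^2h'_{2m})$ and $-|\kappa||h'_{2m}|$ agree to first order. On $\cM$ the gradient has coefficients $\frac12\partial\lambda/\partial\bar h_n$, and $\cJ$ is multiplication by $2in$. This gives $W$.

By \eqref{Q0}, $\mathfrak l=-8m\gamma\kappa^2+O(\mu^3)$.

To compute $R_{22}$, eliminate first $\cR^\perp$, and then the complement of the plane $\{r_b\}$ in sector $1$. Each step contributes $O(\mu^{-2})$. What remains is the inverse of a positive multiple of $\kappa^2$ times \eqref{schur}, evaluated at $2imb+O(\mu)$. This is the direction of the negative eigenvalue. Hence $-\mathfrak m\sim\mu^{-3}$.

Next differentiate $LZ=0$ with respect to $h$ in the direction $W$:
\[
A_1+(\partial_Wd_0)L'Z+L\,\partial_WZ=0 .
\]
Pairing with $Z$ gives $\partial_Wd_0=0$, so $R_{12}=-(\partial_WZ,A_2)$. The vector $r_b$ depends only on $e_m$ and $\arg h_{2m}$. Up to $O(\mu^3)$, $W$ is an infinitesimal rotation of $h_m$ of size $O(\mu^2)$. Thus $\partial_WZ=O(\mu^3)$ and $R_{12}=O(\mu^3)$.

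It remains to compute $R_{33}$. The number $-\frac12R_{33}$ is the critical value of $\frac12(LV,V)+\frac12(\mathcal T(Z,Z),V)$ over $V\perp\ker L$. Eliminating $\cR^\perp$, it is the critical value, over $r_2$ in sector $2$ of $\cR$, of the coefficient of $q^4$ in $\Sigma(w_h+qZ_\cR+q^2r_2)$. At $\kappa=0$ the frequencies in \eqref{Sigma} decouple, so only $n=m$ matters. Take
\[
g_m=h_m+qb(\alpha e^{i\varphi}+\beta e^{-i\varphi})+q^2(\alpha'e^{2i\varphi}+\beta'e^{-2i\varphi}).
\]
The coefficients of $e^{i\varphi}$ and $e^{2i\varphi}$ in the even function $-g_mf_m$ are
\[
qbh_m+q^3b(\alpha\alpha'+\beta\beta'),\qquad q^2\big(h_m(\alpha'+\beta')+\alpha\beta b^2\big),
\]
and the higher ones are $O(q^3)$. Therefore $-\frac12R_{33}=2\kappa^2Q_4+O(\mu^3)$, where $Q_4$ is the critical value of
\begin{align*}
(4-2\gamma)|\alpha'|^2+(4+2\gamma)|\beta'|^2&-8m^2\Re\big(\bar h_m(\alpha\alpha'+\beta\beta')\big)\\
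&-16m^2\big|h_m(\alpha'+\beta')+\alpha\beta b^2\big|^2 .
\end{align*}
As $e_m\to0$ we have $\alpha\to1$ and $\beta\le e_m$. The leading part is $2|\alpha'|^2-8m^2\Re(\bar h_m\alpha')$, whose minimum is $-m^2e_m$. So $|Q_4+m^2e_m|\le Ce_m^2$. Since $a$ is small, $\mathfrak c=8\kappa^2Q_4+O(\mu^3)$ is negative and of size $\sim\mu^2$.
\end{proof}

\section{The homoclinic excursion}\label{hom}
We now move $d$ slightly into the unstable band and let the amplitude of $Z$ vary slowly. It is essential that the constant $C_1$ below does not depend on $N$.

\begin{prop}\label{exc}
There is an absolute constant $C_1\ge10$, and for each $N$ a degree $J$, such that the following holds. Let $h$ be $m$-admissible and $\kappa$ nonresonant. Let $k\ge\mu^{-2C_1}$ be an integer with $k\kappa\in\Z$. Then, starting at any time, there is a connection of duration at most $\mu^{-C_1-2}$ from $h$ to a profile $h'$ of degree at most $J$, with
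\begin{equation}\label{scat}
h'=h+\Delta_0\big(\cX_\kappa(h)+O_*(\mu^2)\big),\qquad 0<\Delta_0\sim\mu^{C_1-3}.
\end{equation}
Its spatial frequencies are at most $10J$, and
\begin{equation}\label{near}
|Y-(0,w_h)|_{N+1}+|p|_{N+1}\le\mu .
\end{equation}
\end{prop}
\begin{proof}
Let $d_2=-\mathfrak m/\mathfrak l$ and $d=d_0+\eta^2d_2$. As $\eta$ runs over $[\mu^{C_1},2\mu^{C_1}]$, the number $\delta=-\kappa^2d$ covers an interval longer than $1/k$. Fix $\eta$ so that $k\delta\in\Z$. Functions of $(x,\varphi)$ are then $2\pi k$-periodic in $y$.

Let $U$ depend also on the slow time $s=\eta(t-t_0)$. The projection of \eqref{grad} onto $\mathcal V$ becomes
\begin{equation}\label{slow}
\mathcal E(U)=\nabla S(U)+\eta\cJ U_s+\eta^2\mathcal IU_{ss}.
\end{equation}

\emph{Step 1: the amplitude equation.} We take
\[
U=w_h+\eta U_1+\eta^2U_2,\qquad U_1=\theta W+qZ,\qquad U_2=u+V,
\]
where $\theta=\int_{-\infty}^sq^2$, $u(s)\in\cM$, $u(-\infty)=0$ and $V(s)\perp\ker L$. The functions $q$, $u_s$ and $V$ will be Schwartz functions of $s$. Then
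\begin{align*}
\mathcal E(U)&=\eta^2\big(LV+q\theta A_1+q_sA_2+q^2A_3\big)+\eta^3\cG+\eta^4\cH,\\
\cG&=\mathcal T(U_1,U_2)+\cJ\partial_sU_2+\mathcal I\partial_s^2U_1+d_2qL'Z .
\end{align*}
The remainder $\cH$ is a quadratic polynomial in $U_1,U_2,\partial_s^2U_2$, whose coefficients are polynomially bounded uniformly in $\eta$. Since $\nabla S$ vanishes on $\cM$ for every $d$, each term of $\cG$ and $\cH$ has a Schwartz factor.

The term of order $\eta^2$ vanishes for
\[
V=V_0(q)=-R(q\theta A_1+q_sA_2+q^2A_3).
\]
The components of $\cG$ along $\ker L$ are
\begin{align}
\Pi_\cM\cG&=\cJ u_s+q\,\Pi_\cM\mathcal T(Z,V)+(q^2)_sW,\label{GM}\\
(\cG,Z)&=q(\mathcal T(Z,Z),u+V)+\theta(A_1,V)-(A_2,V_s)\nonumber\\
&\quad+(\mathcal IZ,Z)q_{ss}+d_2\mathfrak lq .\label{GZ}
\end{align}
Define $u_0(q)$ by requiring \eqref{GM} to vanish when $V=V_0$. Pair this equation with $W$, use $(\cJ u_s,W)=\frac12(\mathcal T(Z,Z),u_s)$, and integrate in $s$. We find
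\[
(\mathcal T(Z,Z),u_0)=\theta^2R_{11}+q^2R_{12}-2q^2(W,W).
\]
Moreover,
\begin{align*}
(\mathcal T(Z,Z),V_0)&=-2q^2R_{33},\\
(A_1,V_0)&=-q\theta R_{11}-q_sR_{12},\\
-(A_2,\partial_sV_0)&=(q_s\theta+q^3)R_{12}+q_{ss}R_{22}.
\end{align*}
When these are inserted in \eqref{GZ}, the terms containing $\theta$ cancel, and
\[
(\cG,Z)=\mathfrak m(q_{ss}-q)+\mathfrak cq^3 .
\]
By Lemma \ref{coef}, $\mathfrak m/\mathfrak c>0$. So this expression vanishes for
\[
q_*=\sqrt{2\mathfrak m/\mathfrak c}\ \operatorname{sech}s,\qquad \int q_*^2\,ds\sim\mu^{-5}.
\]

\emph{Step 2: higher orders.} We add an unknown constant $\nu$ and consider the system
\begin{equation}\label{sys}
\begin{gathered}
V=V_0(q)-\eta R(\cG+\eta\cH),\\
\Pi_\cM(\cG+\eta\cH)=0,\qquad (\cG+\eta\cH,Z)=\nu q_*' .
\end{gathered}
\end{equation}
It is equivalent to $\mathcal E(U)=\eta^3\nu q_*'Z/(Z,Z)$. Write $q=q_*+q_1$, $V=V_0(q)+V_1$ and $u=u_0(q)+u_1$. Then \eqref{sys} becomes
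\begin{align*}
V_1&=-\eta R(\cG+\eta\cH),\\
\cJ\partial_su_1&=-\Pi_\cM\big(q\mathcal T(Z,V_1)+\eta\cH\big),\\
\mathfrak m(\partial_s^2-1+6\operatorname{sech}^2s)q_1-\nu q_*'
&=-\mathfrak c(3q_*q_1^2+q_1^3)-\ell-\eta(\cH,Z),
\end{align*}
where $\ell=q(\mathcal T(Z,Z),u_1+V_1)+\theta(A_1,V_1)-(A_2,\partial_sV_1)$.

The $L^2$ kernel of $\partial_s^2-1+6\operatorname{sech}^2s$ is spanned by $q_*'$. By variation of constants, the left side of the last equation has a right inverse which is continuous from the Schwartz space $\mathcal S$ to $\mathcal S\times\R$. Substitute the first equation in the second, and both in $\ell$. We obtain a fixed point equation $\mathbf x=\Psi(\mathbf x)$ for $\mathbf x=(V_1,\partial_su_1,q_1,\nu)$.

The map $\Psi$ is a polynomial, and each of its terms has a factor $\eta$ or is at least quadratic in $q_1$. Its multilinear coefficients are continuous on $\mathcal S$, with bounds $\lesssim K=\mu^{-C}$ between suitable seminorms. Here $C$ depends neither on the seminorm nor on $C_1$. Choose $C_1$ so that $\eta\le K^{-4}$. Starting from $\mathbf x_0=0$, induction shows that the iterates satisfy
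\[
\mathbf x_i=O(K\eta),\qquad \mathbf x_{i+1}-\mathbf x_i=O\big(K\eta(K^2\eta)^i\big)
\]
in every weighted Schwartz seminorm, with constants depending on $i$ and the seminorm. Given $N'$, we stop after finitely many steps and obtain
\[
\mathcal E(U)=\eta^3\nu q_*'Z/(Z,Z)+O(\eta^{N'})\quad\text{in }\mathcal S .
\]

\emph{Step 3: the constant $\nu$ is negligible.} Both limits $U(\pm\infty)$ lie in $\cM$, where $S=0$, and $\cJ$ is antisymmetric. Hence \eqref{slow} gives $\int(\mathcal E(U),U_s)\,ds=0$. Since $(Z,U_s)=\eta q_s(Z,Z)$,
\[
\eta^4\nu\int q_*'q_s\,ds=O(\eta^{N'}).
\]
The integral is $\sim\mu^{-5}$. Therefore $\mathcal E(U)=O(\eta^{N'-2})$.

\emph{Step 4: conclusion.} Cut off $U$ smoothly to its limits in the region $\mu^{-1}\le|s|\le2\mu^{-1}$. This causes errors smaller than any power of $\mu$. We use the interval $|s|\le3\mu^{-1}$.

The full expression \eqref{grad} has degree at most $8J$. Together with its $s$-derivatives, it is polynomially bounded. Its modes outside $\mathcal V$ have weight at least $\rho^J$, so they are $O(\mu^{-C+J/n_0})$. We take $J\ge n_0(N+C+1)$ and $N'$ large, and obtain \eqref{conn}.

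The functions $U_1$ and $U_2$ are polynomially bounded, so \eqref{near} holds if $C_1$ is large. The final state is $w_{h'}=w_h+\eta\theta(\infty)W+\eta^2u(\infty)$, with $\theta(\infty)\sim\mu^{-5}$. Lemma \ref{coef} now gives \eqref{scat}, again for large $C_1$.
\end{proof}

\section{The energy cascade}

\subsection{Control of the harmonics}
Let $I=\{n:1\le|n|\le J,\ |n|\ne m\}$ and $z=(h_n)_{n\in I}$, with $z_n=0$ for $n\notin I$. For $\zeta\in\mathbb C$ define
\[
(\mathcal A_\zeta z)_n=\frac1n\big(\bar\zeta z_{n+m}-\zeta z_{n-m}\big),\qquad n\in I .
\]
Let $\zeta\mathbf 1$ be the profile with coefficient $\zeta$ at $2m$, $\bar\zeta$ at $-2m$, and no others. For $n>0$, $n\ne m$, we have $\partial\mathcal C/\partial\bar h_n=i(\bar h_mh_{n+m}-h_mh_{n-m})$. So the $z$ part of \eqref{X} is
\begin{equation}\label{Xz}
\gamma\kappa\Big(m\mathcal A_{h_m}z-\frac12h_m^2\mathbf 1\Big)
+\frac{i\gamma|\kappa|}2|h_m|^2\frac{h_{2m}}{|h_{2m}|}\mathbf 1 ,
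\end{equation}
while $\cX_\kappa(h)_m=-ih_m+O(\mu)$.

Thus $h_m$ rotates, and $z$ changes slowly. A \emph{revolution} is a sequence of excursions, stopped when the sum of their $\Delta_0$ first exceeds $2\pi$. Since $H$ is invariant under translations of $h$, the field $\cX_\kappa$ preserves $E$. So one revolution changes $E$ by $O_*(\mu^2)$. One doubling will use at most $\mu^{-11/10}$ revolutions, and hence
\begin{equation}\label{dE}
E\ \text{changes by at most}\ \mu^{1/2}.
\end{equation}

It is therefore enough to follow $z$, because $|h_m|$ is then determined by $E$. In the next two lemmas, the moduli $|h_n|$ stay within $O_*(\mu^{1/320})$ of those on the path being followed. We assume that all profiles whose moduli are within weighted distance $\mu^{1/1000}$ of that path are $m$-admissible. This will be checked in the application. We also fix $k\ge\mu^{-2C_1}$.

\begin{lem}\label{step}
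Let $\tau=\mu^{1/40}$ and $|\zeta|,|\zeta'|\lesssim1$. In $O(\mu^{-1})$ revolutions one can pass from $z$ to $z+\tau(\mathcal A_\zeta z+\zeta'\mathbf 1)+O_*(\tau^2)$.
\end{lem}
\begin{proof}
Fix $|\xi_1|,|\xi_2|\le1/8$. With $\mathsf u=h_m/|h_m|$, the value we would like to use is
\[
\kappa_*=2\mu\big(1+\Re(\xi_1\bar{\mathsf u}+\xi_2\bar{\mathsf u}^2)\big)\in[\tfrac32\mu,\tfrac52\mu].
\]
We must adjust it so that it is nonresonant and lies in $k^{-1}\Z$. For $\pm\kappa>0$,
\[
\Gamma_\kappa(h)=\gamma+|\kappa|G_\pm,\qquad G_\pm=e_m|h_{2m}|\mp4m^2\mathcal C(h).
\]
Condition \eqref{nonres} excludes at most $J^2$ intervals of length $2\mu^{3/2}$ for $\Gamma_\kappa$. If $|G_+|\ge\mu^{1/5}$, the range $|\kappa-\kappa_*|\le\mu^{6/5}$ moves $\Gamma_\kappa$ by at least $\mu^{7/5}$, and we choose an allowed $\kappa$ there. Otherwise $G_-\gtrsim1$, and we choose any allowed $\kappa\in[-3\mu,-\mu]$.

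During a revolution the state is $(e^{-i\vartheta}h_m,z)+O_*(\mu)$, where $\vartheta$ is the running sum of the $\Delta_0$. Along the exact rotation, $e^{2i\vartheta}G_+$ is a polynomial of degree four in $e^{i\vartheta}$, with leading coefficient of size $\sim|h_m|^2|h_{2m}|\sim1$. So the second case occurs only within $O(\mu^{1/20})$ of its four roots. Summing \eqref{scat} and using \eqref{Xz}, the change of $z$ in one revolution is
\[
2\pi\mu\gamma\Big(m|h_m|\mathcal A_{\xi_1}z-\frac12|h_m|^2\xi_2\mathbf 1+i|h_m|^2\frac{h_{2m}}{|h_{2m}|}\mathbf 1\Big)+O_*(\mu\tau^2).
\]

With suitable $\xi_1,\xi_2$, a number $\sim\tau/\mu$ of revolutions gives the desired result, except that $h_{2m}$ is rotated by an angle $O(\tau)$. We then take $\xi_1=\xi_2=0$. Each further revolution rotates $h_{2m}$ by an angle $\sim\mu$, and changes $|h_{2m}|$ and the rest of $z$ by $O_*(\mu\tau^2)$. After $O(\mu^{-1})$ of them, the argument of $h_{2m}$ is correct up to $O(\mu)$.
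\end{proof}

A \emph{link} is a pair $(n,n+m)$ of elements of $I$, identified with $(-n-m,-n)$. Let $\mathcal B^n_\zeta$ be the part of $\mathcal A_\zeta$ which couples the two ends of this link.

\begin{lem}\label{link}
For every link and $|\zeta|\lesssim1$, one can pass from $z$ to $\exp(\mathcal B^n_\zeta)z$, with an error of norm at most $\mu^{1/400}$, in at most $\mu^{-21/20}$ revolutions.
\end{lem}
\begin{proof}
Let $\tau_1=\tau^{1/4}$ and $\tau_2=\tau^{1/8}=\mu^{1/320}$. Note that $\|\mathcal A_\zeta\|\lesssim\rho^2$. Repeating Lemma \ref{step}, we realize $\exp(\tau_i\mathcal A_\zeta)$ with error $O_*(\tau_i\tau)$.

A direct computation gives $\mathcal A_1\mathcal A_i-\mathcal A_i\mathcal A_1=-2iD$, where $D$ is diagonal:
\[
D_n=\frac{1_{n+m\in I}}{n(n+m)}-\frac{1_{n-m\in I}}{n(n-m)} .
\]
A group commutator therefore realizes $\exp(\pm2i\tau_1^2D)$ with error $O_*(\tau_1^3)$. These maps are isometries. By repetition we realize $e^{i\sigma D}$ for $|\sigma|\lesssim1$, with error $O_*(\tau_1)$.

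The operator $e^{-i\sigma D}\mathcal A_\zeta e^{i\sigma D}$ is obtained from $\mathcal A_\zeta$ by replacing $\zeta$ on each link with $\zeta e^{-i\sigma\mathfrak g_n}$, where $\mathfrak g_n=D_{n+m}-D_n$. These gaps are distinct:
\begin{itemize}
\item For $m=1$, $\mathfrak g_2=-\frac14$. For $m=2$, $\mathfrak g_{-1}=\frac83$, $\mathfrak g_1=-\frac85$ and $\mathfrak g_4=-\frac1{16}$.
\item If $n'=n+m>J-m$, then $\mathfrak g_n=-\frac{n'-4m}{n'(n'-m)(n'-2m)}$. These one or two numbers are distinct and lie in $(-\frac1{100},0)$.
\item On the other links, both ends are given by $D_n=-\frac{2m}{n(n^2-m^2)}$, which is increasing and strictly concave for $n>m$. These gaps lie in $(0,1)$ and decrease strictly.
\end{itemize}

By the linear independence of exponentials, $\mathcal B^n_\zeta$ is a sum of $O(1)$ operators $e^{-i\sigma_rD}\mathcal A_{\zeta_r}e^{i\sigma_rD}$ with $|\sigma_r|,|\zeta_r|\lesssim1$. The product of the maps $e^{-i\sigma_rD}\exp(\tau_2\mathcal A_{\zeta_r})e^{i\sigma_rD}$ realizes $\exp(\tau_2\mathcal B^n_\zeta)$ with error $O_*(\tau_2^2)$. We repeat it $[1/\tau_2]$ times. Only one link is involved, so $\|\exp(\sigma\mathcal B_\zeta^n)\|\lesssim\rho^2$ for $|\sigma|\le1$. The total error is thus $O_*(\tau_2)\le\mu^{1/400}$. Lemma \ref{step} has been used $O((\tau\tau_1\tau_2)^{-1})=O(\mu^{-11/320})$ times.
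\end{proof}

For $n>0$ the flow of $\mathcal B^n_\zeta$ is
\[
\dot z_n=\frac{\bar\zeta}nz_{n+m},\qquad \dot z_{n+m}=-\frac{\zeta}{n+m}z_n .
\]
For a suitable argument of $\zeta$, it rotates the vector $(\sqrt n\,|z_n|,\sqrt{n+m}\,|z_{n+m}|)$. So $e_n/n+e_{n+m}/(n+m)$ can be divided between the two harmonics in any proportion. For $m=2$, the link $(-1,1)$ gives $\dot z_1=-\zeta\bar z_1$. With $\zeta=(\log4)z_1^2/|z_1|^2$, this divides $z_1$ by $4$.

\subsection{Doubling the frequency}
A profile of degree at most $J$ is \emph{prepared} if
\[
|E(h)-a|\le\frac a{1000},\qquad\Big|e_2-\frac a5\Big|\le\frac a{1000},\qquad\sum_{|n|\ge3}\rho^{|n|}|h_n|\le1 .
\]

\begin{prop}\label{double}
There is an absolute constant $C_2$ such that the following holds for $\mu\le\mu_0(a,N)$ and $k\ge\mu^{-2C_1}$. Starting at any time, a prepared profile $h$ is joined by a chain of connections, of total duration between $1$ and $\mu^{-C_2}$, to a profile $\frac12\hat h(2\,\cdot)$ of degree at most $J$, where
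\[
|E(\hat h)-E(h)|\le2\mu^{1/2},\quad\Big|e_2(\hat h)-\frac a5\Big|\le\frac a{1000},\quad\sum_{|n|\ge3}(2\rho)^{|n|}|\hat h_n|\le1 .
\]
Each connection satisfies \eqref{near} for an admissible profile whose energy is within $\mu^{1/2}$ of $E(h)$.
\end{prop}
\begin{proof}
Let $e$ be the initial value of $e_2$. Below, $o(1)$ refers to $\mu\to0$.

\emph{Creating the fourth harmonic.} Take $m=1$ and $\omega=1$. By Lemma \ref{link}, move one quarter of $e_2/2$ across the link $(2,3)$. Then empty the third harmonic across the link $(3,4)$. Throughout, $e_1\ge0.7a$, $e_2\ge0.14a$, $e_n\le0.21a$ for $n\ge2$, and $\|h\|\lesssim\rho^4$. So \eqref{adm} holds with room to spare. At the end,
\[
e_2=\tfrac34e+o(1),\qquad e_4=\tfrac12e+o(1),\qquad
\mathcal N:=\sum_{n\ \mathrm{odd}}\rho^{|n|}|h_n|\le\rho .
\]
In particular $e_2-e_4\ge a/25$, and the profile is $2$-admissible.

\emph{Removing the odd harmonics.} Take $m=2$. While $\mathcal N>\mu^{N+2}$, set $\omega=\min(1,\mathcal N)$ and perform the following round. Starting from the highest odd harmonic, empty $h_{n+2}$ into $h_n$ for each odd $n\ge1$. Then divide $h_1$ by $4$.

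After an exact transfer, the new $|h_n|$ is at most $|h_n|+\sqrt3|h_{n+2}|$. So a transfer does not increase $\mathcal N$, and at most doubles it on the way. Because of the weight $\omega$, each use of Lemma \ref{link} adds at most $\omega\mu^{1/400}$ to $\mathcal N$. Hence one round at least halves $\mathcal N$, and $O(\log\mu^{-1})$ rounds suffice.

In these rounds the even harmonics other than $h_{\pm2}$ change by $O(\mu^{1/400}\log\mu^{-1})$ in norm. The energy of the odd harmonics does not increase, up to $o(1)$. By \eqref{dE}, $e_2$ does not decrease, up to $o(1)$. Also $\|h\|\lesssim\rho^4$ with the current $\omega$. So \eqref{adm} continues to hold with room to spare.

\emph{Restoring the proportions.} Take $\omega=\mu^{N+2}$. Apply Lemma \ref{step} $O(1/\tau)$ times with $\zeta=0$, to raise $e_4$ to $a/5+o(1)$. Here $e_2\ge0.7a$, and the total error is $O_*(\tau)$. Thus $\mathcal N\le2\mu^{N+2}$.

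Finally, multiply the odd harmonics of the shear wave by a smooth cutoff over one unit of time. This keeps $\cD=0$ and gives $|\cF|_N\lesssim\mu^{N+2}$, so it is a connection. The resulting profile $h^\sharp$ has only even harmonics, and $\sum_{|n|\ge6}\rho^{|n|}|h_n^\sharp|\le2$. Put $\hat h_n=2h^\sharp_{2n}$. Then $e_n(\hat h)=e_{2n}(h^\sharp)$, and
\[
\sum_{|n|\ge3}(2\rho)^{|n|}|\hat h_n|\le4(2/\rho)^3\le1 .
\]
We have used at most $\mu^{-11/10}$ revolutions, each of duration $O(\mu^{1-2C_1})$. So $C_2=2C_1+1$ suffices.
\end{proof}

\subsection{Finite time blowup}
\begin{proof}[Proof of Theorem \ref{main}]
Fix $a$ small in terms of $\epsilon$, $n_0$ and $c_0$. Fix $c\in(0,\frac1{2C_2})$ with $(1+c)/(1-cC_2)\le1+\epsilon$. Choose $N_0$ large in terms of $M$ and $c$, and then an integer $k_0$ large in terms of all these. Put
\[
k_i=2^ik_0,\qquad\mu_i=k_i^{-c}.
\]
Choose a nondecreasing sequence $N_i\to\infty$, starting at $N_0$, which grows so slowly that $\mu_i\le\mu_0(a,N_i)$ and $10J(N_i)\le\mu_i^{-1}$. We may assume that $J$ is nondecreasing in $N$.

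Let $h^0$ have real coefficients, with $e_1=4a/5$, $e_2=a/5$ and no other harmonics. It is even, so $w_{h^0}=0$ at $t=0$. Apply Proposition \ref{double} with $(\mu_i,N_i,k_i)$ to $h^i$, and let $h^{i+1}=\hat h^i$. Each $h^i$ is prepared, since $\rho_{i+1}\le2\rho_i$ and $\sum\mu_i^{1/2}$ is as small as we wish.

Let $t_0=0$. Let $(Y^i,p^i)$ be the $i$-th chain, started at time $k_it_i$ and ending at time $k_it_{i+1}$. Then
\[
k_i^{-1}\le t_{i+1}-t_i\le k_i^{-1+cC_2}.
\]
Hence $t_i$ increases to a limit $T<\epsilon$, and for $t\in[t_i,t_{i+1}]$,
\begin{equation}\label{time}
\tfrac12k_i^{-1}\le T-t\le Ck_i^{-1+cC_2}.
\end{equation}
On this interval define
\[
\overline Y(t,y)=k_i^{-1}Y^i(k_it,k_iy),\qquad p(t,y)=p^i(k_it,k_iy).
\]
These functions are $2\pi$-periodic in $y$. Near $t_{i+1}$, both definitions give the shear wave $k_{i+1}^{-1}w_{h^{i+1}}(k_{i+1}t,k_{i+1}y_1)$. So $(\overline Y,p)$ is smooth on $[0,T)\times\T^2$.

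An admissible profile satisfies $\sum|n||h_n|\le C\sqrt a$. By \eqref{near}, $|\partial\overline Y|_0\le C\sqrt a$. For $b\le N_i$, on each piece of the $i$-th chain,
\[
|\partial\overline Y|_b+|\nabla p|_b\le C_bk_i^{2b+2},\qquad
|\cF(\overline Y,p)|_b+|\cD(\overline Y)|_b\le2k_i^{b+1-cN_i}.
\]
Lemma \ref{fix} gives a smooth $\chi$ such that $Y=\overline Y+\nabla\chi$ satisfies $\cD(Y)=0$. It vanishes near $t=0$. Define
\[
f=\cF(Y,p)=\cF(\overline Y,p)+\Box\nabla\chi+\cof(\nabla^2\chi)\nabla p .
\]
For each $b$ there is $B_b$, depending only on $b$, such that
\[
\|f\|_{C^b([t_i,t_{i+1}]\times\T^2)}+\|\nabla\chi\|_{C^{b+2}([t_i,t_{i+1}]\times\T^2)}\le B_bk_i^{B_b-cN_i}
\]
whenever $cN_i\ge B_b$. Since $N_i\to\infty$, all derivatives of $f$ and $\nabla\chi$ tend to zero as $t\to T$. So $f$, extended by zero, is smooth. Our choice of $N_0$ and $k_0$ gives $\|f\|_{C^M}\le\epsilon$.

It remains to check (i)--(iii). Let $t\in[t_i,t_{i+1}]$. By \eqref{near}, $\partial Y(t)$ is within $C\mu_i$ in $L^\infty$ of $(0,(\partial w_h)(k_it,k_iy_1))$, for an admissible $h$ with $|E(h)-a|\le2\sum_j\mu_j^{1/2}$. This proves (i). All spatial frequencies of this shear wave are at least $k_i$. Hence $\partial Y(t)\to0$ weakly, and
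\[
\|\partial Y(t)\|_{H^s}\ge C^{-1}\sqrt a\,k_i^s .
\]
The frequencies of $\overline Y(t)$ are at most $10J(N_i)k_i\le k_i^{1+c}$, so $\|\partial Y(t)\|_{H^s}\le C_sk_i^{(1+c)s}$. Together with \eqref{time}, these bounds prove (ii). Finally, $|\overline Y|\le Ck_i^{-1}$ and $|p|\le\mu_i$, which completes the proof of (iii).
\end{proof}

\end{document}
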